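\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Bubbling and smooth naked singularities\\ for the Einstein vacuum equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every spacetime dimension at least six, we construct smooth complete vacuum initial data, with locally Kaluza--Klein asymptotics, which develop a curvature singularity visible from infinity. The metric is smooth across both the past and the future light cone of the singularity.
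\end{abstract}

A basic question about the Einstein equations is whether regular initial data can develop a curvature singularity that distant observers see. The weak cosmic censorship conjecture \cite{C99} predicts that such \emph{naked singularities} do not occur for generic data. Whether they occur at all has depended on the matter model and on the regularity allowed:

\begin{itemize}
\item (Scalar fields) Christodoulou \cite{C94} constructed naked singularities whose data have limited H\"older regularity on the past light cone of the singular point. Choptuik's critical solution is smooth there. Its existence was proved by Reiterer and Trubowitz \cite{RT}, on a neighbourhood of the solid past cone.

\item (Vacuum) Rodnianski and Shlapentokh-Rothman \cite{RSR}\cite{SR} constructed naked singularities in dimension $3+1$, and An and Zhang \cite{AZ} obtained higher dimensional ones from Christodoulou's solutions. These data also have limited regularity.

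\item (Fluids) Guo, Had\v{z}i\'c and Jang \cite{GHJ} obtained naked singularities from smooth data for the Einstein--Euler system.

\item (Numerics) Simulations of black strings \cite{LP} indicate that smooth vacuum data with Kaluza--Klein asymptotics can become nakedly singular.
\end{itemize}

The rigorous examples above are all modelled on self-similar solutions. To our knowledge, it has remained open in every dimension to construct a naked curvature singularity from \emph{smooth vacuum} data.

We approach this problem through a mechanism from gauge theory. Yang Li \cite{Li} builds singular Hermitian Yang--Mills connections from the following data:
\begin{itemize}
\item A codimension four locus, and a family of four dimensional bubbles whose moduli space is a cone.
\item A map from the locus to this cone, which prescribes the transverse bubble at each point and solves a linear equation (the Fueter equation).
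\item A small overall factor $\epsilon$ in front of this map.
\end{itemize}
Each zero of the map becomes a singular point of an exact solution, while the energy stays bounded. We carry this idea over to Lorentzian geometry. The bubble is the Eguchi--Hanson space, the locus is timelike, and the Fueter equation becomes the wave equation.

Let $X=T^*S^2$ with zero section $S_0$. We identify $X\setminus S_0$ with $(\R^4_x\setminus 0)/\pm1$ and put $r=|x|$. Let $(t,y)\in\R\times\R/2\pi\Z$, and consider the six dimensional manifold
\[
\mathcal M=\Big(\{|t|<\tfrac34\}\cup\big\{t>\tfrac12,\ r>t-\tfrac15-\tfrac1{20}(t+\tfrac12)^{-1/2}\big\}\Big)\setminus\mathcal P,
\quad \mathcal P=\{t=y=0\}\times S_0 .
\]

\begin{thm}\label{main}
For every sufficiently small $\epsilon>0$ there is a smooth Lorentzian metric $g$ on $\mathcal M$ with $\Ric(g)=0$ and the following properties.
\begin{enumerate}
\item The hypersurface $\Sigma=\{t=-\frac12\}\cong S^1\times X$ is spacelike and complete. There is a flat metric $g_\infty=-dt^2+L^2dy^2+|dx|^2$ such that on $\{r\geq\frac14\}$ we have $|\partial^j(g-g_\infty)|\leq C\epsilon r^{-3/2}$ for $j\leq2$. On the part of this region in $\Sigma$, also $|\partial g|\leq C\epsilon r^{-9/4}$.
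\item For $p\in S_0$, the curve $\Gamma(t)=(t,0,p)$, $-\frac12\leq t<0$, is a timelike geodesic of finite length. Along it the Kretschmann scalar is comparable to $\epsilon^{-4}\exp(2/\sin^2(t/2))$.
\item The whole of $\Gamma$ lies in the past of one point of a future complete null geodesic which escapes to $r=\infty$.
\item The maximal globally hyperbolic development of $\Sigma$ has incomplete future null infinity, in the sense made precise in Corollary \ref{scri}.
\end{enumerate}
\end{thm}

Products with flat tori give examples in all higher dimensions. The sphere $\mathcal P$ has zero size, so the singularity is an isolated point of an otherwise smooth vacuum spacetime. In particular the solution extends smoothly across its Cauchy horizon. Finite covers in $y$ give any number of singular points.

The idea is to let the area parameter of the bubble be
\begin{equation}\label{zeta0}
\zeta_0=\epsilon^2\big(F(t+y)+F(t-y)\big),\qquad F(s)=\exp\big(-1/\sin^2(s/2)\big).
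\end{equation}
For $|t|\leq1$, this solution of the wave equation is positive except at the origin, where it vanishes to infinite order. The bubble is therefore far smaller than the scale on which it varies, all the way up to the singular point. We correct the resulting ansatz to infinite order, and then solve the Cauchy problem in both time directions from the singular slice $t=0$.

\begin{rmk} We record the limits of the theorem and the sources of the method.
\begin{itemize}
\item The data are highly special, so the generic form of cosmic censorship is not contradicted. The spatial end is $S^1\times\R^4/\pm1$, and we prove nothing in dimension $3+1$.
\item Slow motion in a moduli space goes back to Manton \cite{Man}. That the moduli of extra dimensions can run into singular points is a familiar expectation in string theory \cite{Wit}. Eguchi--Hanson bubbles were varied along a submanifold by Joyce and Karigiannis \cite{JK}, and in time under Ricci flow in \cite{BK}\cite{DO}.
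\item Improving an ansatz to high order and then solving from the blow-up time is the strategy of Krieger, Schlag and Tataru \cite{KST}. Alternating inner and outer corrections for the Einstein equations appear in Hintz's gluing of small black holes \cite{Hin}.
\end{itemize}
\end{rmk}

\section{A model Ricci-flat metric}

Let $\sigma_1,\sigma_2,\sigma_3$ be the standard orthonormal coframe on the unit sphere in $\C^2=\R^4$, with $\sigma_3$ dual to the Hopf action. For $\zeta>0$, the Eguchi--Hanson metric
\[
\gamma_\zeta=\frac{r^2}{\ell^2}(dr^2+r^2\sigma_3^2)+\ell^2(\sigma_1^2+\sigma_2^2),\qquad \ell^4=r^4+\zeta^2,
\]
is smooth, complete and hyperk\"ahler on $X$, where $r^2$ is the fibre norm. The dilation $x\mapsto sx$ pulls $\gamma_{s^2\zeta}$ back to $s^2\gamma_\zeta$. The volume form is the Euclidean one for every $\zeta$, and $\gamma_\zeta=|dx|^2+O(\zeta^2r^{-4})$ for $r^2\geq\zeta$.

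The metric is invariant under $U(2)$ and complex conjugation. \emph{All tensors below are invariant under these symmetries, and spacetime tensors also under $t\mapsto-t$ and $y\mapsto-y$.} When a linear construction is not canonical, we average it.

Let $\varsigma$ equal $-\gamma_\zeta$ on the $(dr,\sigma_3)$-plane and $\gamma_\zeta$ on the orthogonal plane. The variation
\[
o=\partial_\zeta\gamma_\zeta=\zeta\ell^{-4}\varsigma
\]
is trace-free and divergence-free, and $\int_X|o|^2=\pi^2$ for every $\zeta$.

Over a point $(t,y)$, a spacetime tensor is a collection of tensors on the fibre $X$. Let $A$ act on these as $\nabla^*\nabla$ on functions and 1-forms, and as the Lichnerowicz operator $\nabla^*\nabla-2\Rm$ on symmetric 2-tensors. Then $Ao=0$. We write $\langle\,,\rangle$ and $\|\cdot\|$ for the $L^2(X)$ product and norm. We write $C^{j,\alpha}_b$ for the scale invariant H\"older spaces with weight $\ell^b$.

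\begin{lem}\label{fibre}
The following hold with constants independent of $\zeta$.
\begin{enumerate}
\item The operator $A:C^{j+2,\alpha}_{-1/2}\to C^{j,\alpha}_{-5/2}$ is an isomorphism on functions and on 1-forms. On symmetric 2-tensors it is an isomorphism between the orthogonal complements of $o$.
\item If $\langle u,o\rangle=0$, then $\langle Au,u\rangle\geq c(\|\nabla u\|^2+\|u/\ell\|^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
By scaling take $\zeta=1$. For weights in $(-2,0)$ the operator is Fredholm, and its kernel and cokernel consist of the decaying solutions of $Au=0$ \cite{Bar}\cite{Biq}. For functions and 1-forms these vanish by the maximum principle. For symmetric 2-tensors they form a three dimensional space \cite[\S1]{Biq}, whose $U(2)$-invariant part is $\R o$. This proves (1).

Trace-free symmetric tensors are triples of anti-self-dual 2-forms, on which $A$ is the Hodge Laplacian. Hence $A\geq0$. By Hardy's inequality $\|u/\ell\|\leq C\|\nabla u\|$ and the decay of $\Rm$, the form $\langle Au,u\rangle$ is a compact perturbation of $\|\nabla u\|^2$. It is therefore coercive on any closed complement of its kernel. The condition $\langle u,o\rangle=0$ defines such a complement, because $\ell o\in L^2$.
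\end{proof}

Now let $\zeta$ be a positive function of $(t,y)$, and set
\[
g_\zeta=-dt^2+dy^2+\gamma_{\zeta(t,y)},\qquad \Box_0=-\partial_t^2+\partial_y^2 .
\]
The indices $\alpha,\beta$ refer to $t,y$.

\begin{lem}\label{ricci}
We have $\Ric(g_\zeta)=-\frac12(\Box_0\zeta)\,o+P$, where
\[
P=-\tfrac12\,\partial^\alpha\zeta\,\partial_\alpha\zeta\;\partial_\zeta(\zeta\ell^{-4})\,\varsigma-\tfrac14|o|^2\,d\zeta\otimes d\zeta,
\qquad \langle P,o\rangle=0 .
\]
\end{lem}

\begin{proof}
The second fundamental forms of the fibres are $\kappa_\alpha=\frac12(\partial_\alpha\zeta)\,o$, which are trace-free and divergence-free. So the mixed components of $\Ric$ vanish, the base components are $-\tr(\kappa_\alpha\circ\kappa_\beta)$, and the fibre part is $-\partial^\alpha\kappa_\alpha+2\kappa^\alpha\circ\kappa_\alpha$. Now use $\partial_\zeta o-o\circ o=\partial_\zeta(\zeta\ell^{-4})\varsigma$. Finally, $\langle P,o\rangle$ is a multiple of $\partial_\zeta\int_X|o|^2=0$.
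\end{proof}

Let $\beta_gk=\dv k-\frac12d\tr k$ be the Bianchi operator, and $\delta^*$ the symmetrised covariant derivative. For constant $\zeta$ and tensors independent of $(t,y)$, write $\mathring\beta$ for the Bianchi operator and $\mathring L$ for the linearised Ricci operator. Then
\begin{equation}\label{frozen}
\mathring Lk=\tfrac12Ak+\delta^*\mathring\beta k,\qquad \mathring\beta A=A\mathring\beta,\qquad\mathring\beta o=0 .
\end{equation}
When $\zeta$ varies, we apply these operators fibre by fibre.

\section{Main ansatz}

We work over $\mathcal B=([-1,1]\times S^1)\setminus\{0\}$, with $|y|\leq\pi$. Put
\[
\lambda=\zeta_0^{1/2},\qquad \rho=|t|+|y|,\qquad\mu=\rho^{-3}.
\]
From now on $\partial$ denotes $\partial_t$ or $\partial_y$ unless stated otherwise, and constants are independent of $\epsilon$. From (\ref{zeta0}),
\begin{gather}
|\partial^j\zeta_0|\leq C_j\mu^j\zeta_0,\qquad \epsilon e^{-C/\rho^2}\leq\lambda\leq C\epsilon e^{-c/\rho^2},\label{flatness}\\
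\lambda(t',y')\leq C\lambda(t,y)\quad\text{if }\ |t'|+|y'-y|\leq|t|.\label{monotone}
\end{gather}
The last inequality holds because $F(s)$ increases with $|s|$ on $[-\pi,\pi]$. By (\ref{flatness}), $\mu\leq C_\delta\lambda^{-\delta}$ for every $\delta>0$.

Let $\mathcal N_R=\{r+|t|<R\}\subset\mathcal B\times X$. A smooth tensor on $\mathcal N_R$, depending on $\epsilon$, belongs to $\cS^{a,b}$ if
\[
\ell^i|\nabla^i\partial^ju|\leq C_{i,j,\delta}\,\lambda^{a-\delta}\ell^b\qquad\text{for all }i,j\geq0\text{ and }\delta>0 .
\]
Here $\ell$, the fibre derivative $\nabla$ and the norm come from $dt^2+dy^2+\gamma_{\zeta_0}$. We write $\cS^a$ for the analogous class of functions on $\mathcal B$, and $\cS^\infty=\bigcap_a\cS^{a,0}$. Since $\lambda\leq\ell\leq C$,
\[
\cS^{a,b}\subset\cS^{a-c,b+c}\cap\cS^{a,b-c}\qquad(c\geq0).
\]
For $a>0$, elements of $\cS^{a,b}$ extend smoothly by zero across $\{t=y=0,\ r>0\}$.

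Call $(\zeta,h)$ \emph{admissible} if $\zeta/\zeta_0-1\in\cS^{1/8}$ and $h\in\cS^{5/2,-1/2}$, and both are pointwise at most $1/100$. The classes do not change if $\gamma_{\zeta_0}$ is replaced by $\gamma_\zeta$. The goal of this section is:

\begin{prop}\label{ansatz}
There is an admissible pair $(\zeta,h)$ on $\mathcal N_{13}$ such that $\Ric(g_\zeta+h)\in\cS^\infty$ and
\begin{equation}\label{sharp}
\ell^i|\nabla^i\partial^jh|\leq C_{i,j}\,\mu^{2+j}\lambda^2 .
\end{equation}
\end{prop}

The absence of any loss $\lambda^{-\delta}$ in (\ref{sharp}) is needed for the energy estimate.

\subsection{Linear theory away from the bubble}

Let $g_0=-dt^2+dy^2+|dx|^2$, with wave operator $\Box=\Box_0+\Delta_x$, Bianchi operator $\beta_0$, and linearised Ricci operator $L_0=-\frac12\Box+\delta^*\beta_0$. Define $\cS_0^{a,b}$ on $\{r>0\}$ like $\cS^{a,b}$, using $r$ and flat derivatives. In the rest of this section, each construction may decrease $R$ by an arbitrarily small amount. This allows us to cut off sources, since $\mathcal N_R$ is a flat domain of dependence.

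\begin{lem}\label{flat}
Let $a'>a>0$. If $\Theta\in\cS_0^{a,-9/4}$ and $\beta_0\Theta\in\cS_0^{a',-13/4}$, then there is $k\in\cS_0^{a,-1/4}$ with $L_0k+\Theta\in\cS_0^{a',-9/4}$.
\end{lem}

\begin{proof}
We first show that for $b\in\{-\frac14,-\frac54\}$ and $f\in\cS_0^{a,b-2}$, the equation $\Box u=f$ has a solution in $\cS_0^{a,b}$. On $\R^4\setminus0$, the operator $\Delta_x$ is an isomorphism between weighted H\"older spaces for every non-integer weight. So we can solve successively, fibre by fibre,
\[
\Delta_xu_0=f,\qquad \Delta_xu_{j+1}=-\Box_0u_j,\qquad u_j\in\cS_0^{a,b+2j}.
\]
Let $u'$ be an asymptotic sum of the $u_j$ as $r\to0$. Then $f-\Box u'$ vanishes to infinite order at $r=0$. It is therefore smooth there, with all Cartesian derivatives $O(\lambda^{a-\delta})$. Solve the wave equation with this source and zero data at $t=0$. By Kirchhoff's formula and (\ref{monotone}), the solution obeys the same bounds. Adding it to $u'$ gives $u$.

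Apply this to solve $\Box k'=2\Theta$ with $k'\in\cS_0^{a,-1/4}$, and $\Box W=2\beta_0\Theta$ with $W\in\cS_0^{a',-5/4}$. Then $V=\beta_0k'-W\in\cS_0^{a,-5/4}$ satisfies $\Delta_xV=-\Box_0V$. This holds across $r=0$ as well, because $r^{-5/4}$ is less singular than the Green function. Elliptic estimates in $x$, applied repeatedly to all $\partial^jV$, show that $V$ is smooth, with all derivatives $O(\lambda^{a-\delta})$.

We now find $k''$ with $\Box k''=0$ and $\beta_0k''=V$. Let $m$ range over the five spatial indices. At $t=0$ prescribe $k''=\phi\,dy^2$ and
\[
\partial_tk''_{tm}=\delta_{my}\partial_y\phi-\tfrac12\partial_m\phi-V_m,
\]
with the other time derivatives zero. Then $(\beta_0k'')_m=V_m$ at $t=0$, and the wave equation gives
\[
\partial_t(\beta_0k'')_t=-\Delta_x\phi-\partial_mV_m\qquad\text{at }t=0 .
\]
Choose the radial function $\phi$, by integrating outwards from $r=0$ on each fibre, so that this equals $\partial_tV_t$. The remaining Cauchy data of $\beta_0k''$ and of $V$ vanish by the symmetry in $t$. Hence $\beta_0k''=V$. By (\ref{monotone}), all derivatives of $k''$ are $O(\lambda^{a-\delta})$. Finally $k=k'-k''$ satisfies $L_0k+\Theta=\delta^*W\in\cS_0^{a',-9/4}$.
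\end{proof}

\subsection{Corrections in the characteristic regions}

Let $(\zeta,h)$ be admissible and $g=g_\zeta+h$. For a small tensor $k\in\cS^{a,b}\cap\cS^{2,0}$,
\begin{equation}\label{expand}
\Ric(g+k)-\Ric(g)-\mathring Lk\in\cS^{a,b-1}.
\end{equation}
Indeed, each term on the left either has a base derivative in place of a fibre derivative, which saves a factor $\ell$, or has an extra factor $h$ or $k$, which is $O(\lambda^{2-\delta})$.

Fix a cutoff $\chi(r)$, equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. Put $\Pi E=\pi^{-2}\langle E,\chi o\rangle$, where $o$ and the product are those of the current $\zeta$. Since $|o|\leq C\lambda^2\ell^{-4}$,
\begin{equation}\label{proj}
\Pi\,\cS^{a,b}\subset\cS^{a+b+2}\qquad(b<0).
\end{equation}
We say that $(\zeta,h)$ has \emph{order $a$} if $E=\Ric(g)$ satisfies
\[
E\in\cS^{a,-5/2},\qquad \Pi E\in\cS^{a-3/8}.
\]
The second condition is better by $\lambda^{1/8}$ than what (\ref{proj}) gives. By Lemma \ref{ricci}, for $(\zeta_0,0)$ we have $E=P\in\cS^{4,-4}$ and $\Pi E\in\cS^6$. So this pair has order $5/2$.

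\begin{lem}\label{step}
If $(\zeta,h)$ has order $a\geq5/2$, then there are $k_1\in\cS^{a,-1/2}$, $k_2\in\cS^{a,-1/4}$ and $\eta\in\cS^{a-3/8}$ such that $(\zeta+\eta,\,h+k_1+k_2)$ is admissible and has order $a+\frac18$.
\end{lem}

\begin{proof}
Multiplying a correction by $\chi(\lambda/d)$, for a constant $d>0$, changes it by an element of $\cS^\infty$. For small $d$ it also makes the correction as small as we like. We do this without further comment.

\emph{Step 1: the bubble region.} Cut $E$ off near the boundary of $\mathcal N_R$, and put $c=\pi^{-2}\langle E,o\rangle$. Then $c-\Pi E\in\cS^{a+2}$, so
\[
c\,o\in\cS^{a+13/8,-4}\subset\cS^{a+1/8,-5/2}.
\]
By Lemma \ref{fibre}, solve $\frac12Ak_1=c\,o-E$ on each fibre, with $\langle k_1,o\rangle=0$. After dilating the fibres to $\zeta=1$ the inverse of $A$ is a fixed operator, and $\partial$ becomes $\partial+O(\mu)\mathcal L_{r\partial_r}$. Hence $k_1\in\cS^{a,-1/2}$.

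The Bianchi identity $\beta_gE=0$ gives $\mathring\beta E\in\cS^{a,-5/2}$, for the same reason as in (\ref{expand}). By (\ref{frozen}), $A\mathring\beta k_1=-2\mathring\beta E$. So Lemma \ref{fibre} gives $\mathring\beta k_1\in\cS^{a,-1/2}$. With $g'=g+k_1$, we deduce from (\ref{frozen}) and (\ref{expand}) that
\[
\Ric(g')=c\,o+E_1,\qquad E_1\in\cS^{a,-3/2}.
\]

\emph{Step 2: the almost flat region.} Let $\varphi=1-\chi(r/\lambda^{1/2})$ and $\Theta=\varphi E_1\in\cS_0^{a,-9/4}$. On the support of $\varphi$ we have $g'-g_0\in\cS^{2,0}$. The Bianchi identity for $g'$ gives
\[
\beta_0\Theta=d\varphi*E_1+\varphi(\beta_0-\beta_{g'})E_1-\varphi\,\beta_{g'}(c\,o).
\]
The three terms lie in $\cS^{a,-5/2}$, $\cS^{a+2,-5/2}$ and $\cS^{a+13/8,-5}$ respectively. The first is supported where $r\sim\lambda^{1/2}$, and the others where $r\geq\lambda^{1/2}$. So all of them lie in $\cS_0^{a+3/8,-13/4}$.

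Take $k$ from Lemma \ref{flat} and put $k_2=\varphi k$. Modulo $\cS^{a+2,-9/4}$,
\[
\Ric(g'+k_2)=c\,o+(1-\varphi^2)E_1+\varphi(L_0k+\Theta)+[L_0,\varphi]k .
\]
The second term is supported where $\ell\leq C\lambda^{1/2}$, so it lies in $\cS^{a+1/2,-5/2}$. The third lies in $\cS^{a+3/8,-9/4}$. The last lies in $\cS^{a,-9/4}$ and is supported where $r\sim\lambda^{1/2}$, so it lies in $\cS^{a+1/8,-5/2}$.

Rename $h+k_1+k_2$ as $h$ and put $a'=a+\frac18$. The new error satisfies $E\in\cS^{a',-5/2}$, and so $\Pi E\in\cS^{a'-1/2}$ by (\ref{proj}).

\emph{Step 3: the bubble parameter.} Solve $\Box_0\eta=2\Pi E$ with zero data at $t=0$. By d'Alembert's formula and (\ref{monotone}), $\eta\in\cS^{a'-1/2}$. Hence $\eta/\zeta\in\cS^{a'-5/2}$. Write
\begin{equation}\label{split}
\Ric(g_\zeta+h)=-\tfrac12(\Box_0\zeta)\,o+P+\mathring Lh+Q .
\end{equation}
Here $o\in\cS^{2,-4}$, $P\in\cS^{4,-4}$, $\mathring Lh\in\cS^{5/2,-5/2}$, and $Q\in\cS^{5/2,-3/2}$ by (\ref{expand}).

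Now replace $\zeta$ by $\zeta+\eta$, keeping $h$ fixed. The operator $\zeta\partial_\zeta$ preserves the bounds on $\gamma_\zeta$ and on all coefficients built from it. So each of these four tensors changes by an element of its own class with the first exponent raised by $a'-\frac52$. It follows that the error stays in $\cS^{a',-5/2}$.

Applying $\Pi$ to (\ref{split}) gives $\Pi E=-\frac12\Box_0\zeta+\Phi$, where $\Phi$ is the sum of $\Pi Q\in\cS^3$ and three further terms. Because $\|o\|^2=\pi^2$, $\langle P,o\rangle=0$ and $Ao=\dv o=0$, these three terms are integrals over $\{r\geq1\}$, after integration by parts. They therefore lie in $\cS^4$. This description holds for every admissible $\zeta$. Thus replacing $\zeta$ by $\zeta+\eta$ changes $\Phi$ by an element of $\cS^{3+a'-5/2}$. By the choice of $\eta$, the new $\Pi E$ lies in $\cS^{a'+1/2}\subset\cS^{a'-3/8}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ansatz}]
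Start from $(\zeta_0,0)$ on $\mathcal N_{14}$ and iterate Lemma \ref{step}, decreasing $R$ by less than $1$ in total. Choose the constants $d$ to decrease so fast that the corrections sum asymptotically, as in Borel's lemma. The sum differs from the $n$-th stage by terms whose order in $\lambda$ tends to infinity with $n$. So its Ricci tensor lies in $\cS^\infty$.

Every correction to $h$, except the very first $k_1$, lies in $\cS^{17/8,0}$ and hence satisfies (\ref{sharp}). The source for the first $k_1$ is $P$, which obeys
\[
\ell^i|\nabla^i\partial^jP|\leq C\mu^{2+j}\lambda^{5/2}\ell^{-5/2}
\]
by (\ref{flatness}). Lemma \ref{fibre} then gives (\ref{sharp}) for this term too.
\end{proof}

We cut $h$ off between $r=10$ and $r=11$, and write $\bar g=g_\zeta+h$ on $\mathcal B\times X$. Then $\Ric(\bar g)\in\cS^\infty$ on $\{r\leq10\}$. From now on $\epsilon$ is small, so $\mu\lambda$ is uniformly small.

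\section{Cauchy problem}

\subsection{Construction of the data}

The slice $t=0$ is totally geodesic for $\bar g$ by symmetry. So its induced metric $q$ has $\Scal(q)\in\cS^\infty$ on $\{r\leq10\}$, and the constraint equations reduce to $\Scal=0$. The correction must vanish to infinite order at $y=0$, so we solve for it separately on each fibre.

\begin{lem}\label{constraint}
There is a smooth scalar-flat metric $\hat q$ on $\{t=0\}\setminus\mathcal P$ with $\hat q-q\in\cS^\infty$ on $\{r\leq10\}$. Moreover, there is a constant $L=1+O(\epsilon)$ such that, on $\{r\geq1\}$, the tensor $\hat q-L^2dy^2-|dx|^2$ is $O(\epsilon r^{-2})$ and all its derivatives are $O(\epsilon r^{-3})$.
\end{lem}

\begin{proof}
Write $q=N^2dy^2+\hat\gamma_{ij}(dx^i+Y^idy)(dx^j+Y^jdy)$. The fibres have second fundamental form $\II=(\partial_y\hat\gamma-\mathcal L_Y\hat\gamma)/2N$ and mean curvature $H=\tr\II$. With $\Delta$ and $\dv$ taken for $\hat\gamma$,
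\[
\Scal(q)=\Scal(\hat\gamma)-|\II|^2-H^2-2N^{-1}\big(\Delta N+\partial_yH-Y(H)\big).
\]
Replace $N,Y$ by $N+n,\,Y+Z$ and keep $\hat\gamma$. The new metric has the same $H$ and is scalar-flat exactly when
\begin{align*}
\dv Z&=-Hn,\\
2\Delta n&=N\Scal(q)+n(\Scal(\hat\gamma)-H^2)+2Z(H)+N|\II|^2-\frac{|N\II-\frac12\mathcal L_Z\hat\gamma|^2}{N+n}.
\end{align*}
No $y$-derivatives of the unknowns appear.

Invariant functions and vector fields on $X$ are radial. So we can solve $\dv Z=f$, and $\Delta n=f$ with $n|_{S_0}=0$, by integrating outwards from $S_0$. With suprema over any set $\{r\leq r_1\}$, $r_1\leq\infty$, the solutions satisfy
\[
\sup\big(\ell^{1/2}|Z|+\ell^{3/2}|\nabla Z|\big)\leq C\sup\ell^{3/2}|f|,\qquad \sup|n|\leq C\lambda^{-1/2}\sup\ell^{5/2}|f| .
\]
The coefficients obey, on all of $X$,
\[
|\Scal(q)|+|\Scal(\hat\gamma)|+|\II|^2+|H|/\ell+|\nabla H|\leq C\lambda^{5/2-\delta}\ell^{-5/2},\qquad|\II|\leq C\lambda^{1-\delta}/\ell .
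\]
After eliminating $Z$, the system is therefore a contraction on $\{\sup|n|\leq\frac12\}$, with constant $O(\lambda^{2-\delta})$. Its solution satisfies, for each $r_1$,
\[
\sup_{r\leq r_1}|n|\leq C\lambda^{-1/2}\sup_{r\leq r_1}\ell^{5/2}|\Scal(q)| .
\]
Fibre derivatives are estimated by elliptic regularity at scale $\ell$. The $y$-derivatives solve linear systems with the same contracting part. Thus $n,Z\in\cS^\infty$ on $\{r\leq10\}$, and everywhere they are $O(\lambda^{2-\delta})$ with all scale invariant derivatives. In particular they extend smoothly across $y=0$ for $r>0$.

For $r\geq11$ we have $H=0$ and $\hat\gamma=\gamma_\zeta$. Hence $Z=O(\epsilon r^{-3})$ and $n=n_\infty(y)+O(\epsilon r^{-2})$, and each $x$-derivative gains a factor $r^{-1}$. Let $L(r)$ be the mean of $N+n$ over the circle, and $L=L(\infty)$. For $r\geq13$ use $L(r)^{-1}\int_0^y(N+n)\,dy$ as the new circle coordinate, interpolating with $y$ on $12\leq r\leq13$. In the new coordinates the metric is $L(r)^2dy^2+|dx|^2+O(\epsilon r^{-3})$, which gives the stated decay.
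\end{proof}

\subsection{Metric deviation and energy estimates}

We use the wave gauge relative to $\bar g$. Let $W$ be the $g$-trace of the difference between the connections of $g$ and $\bar g$. For $g=\bar g+v$, the reduced equation $\Ric(g)=\frac12\mathcal L_Wg$ reads
\begin{equation}\label{reduced}
g^{-1}\cdot\bar\nabla^2v+2\overline{\Rm}(v)+\overline{\Ric}*v+\overline{\Rm}*v*v+\bar\nabla v*\bar\nabla v=2\overline{\Ric},
\end{equation}
where the contractions $*$ depend smoothly on $v$. At $t=0$ we take $v=\hat q-q$, and choose the mixed time--space components of $\partial_tv$ so that $W=0$. The other components of $\partial_tv$ are zero. These data lie in $\cS^\infty$ on $\{r\leq10\}$. We use the standard local existence, uniqueness and continuation theory for (\ref{reduced}); see \cite{Rin}.

\begin{thm}\label{deviation}
For small $\epsilon$, this Cauchy problem has a solution $v\in\cS^\infty$ on $\{r+2|t|\leq9\}\subset\mathcal B\times X$, and $\Ric(\bar g+v)=0$ there.
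\end{thm}

By reflection it suffices to treat $t\geq0$. Multiply the data and the right side of (\ref{reduced}) by a cutoff which vanishes if $t^2+y^2\leq d^2$ or $r\geq10$, and equals $1$ if $t^2+y^2\geq4d^2$ and $r\leq9$. The truncated data and source are bounded in $\cS^\infty$, uniformly in $d$. By finite speed of propagation, the solution vanishes near $t=y=0$ and for large $r$. So it lives on a compact region where $\bar g$ is smooth. We estimate it uniformly in $d$.

Let $D$ be the connection which makes $\partial_t,\partial_y$ parallel, equals $\nabla$ along the fibres, and acts on vertical vectors by $D_\alpha=\partial_\alpha+\kappa_\alpha$. It preserves the splitting into base and fibre, and the norm of $dt^2+dy^2+\gamma_\zeta$. Its commutators satisfy
\begin{equation}\label{comm}
|[D_t,D_y]v|\leq C\mu^2|v|,\qquad|[D_\alpha,\nabla]v|\leq C\mu(|\nabla v|+|v|/\ell).
\end{equation}
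We make the bootstrap assumption
\begin{equation}\label{boot}
|D^jv|\leq\lambda^{10},\qquad j\leq5 .
\end{equation}
Then the truncated equation takes the form
\begin{equation}\label{linear}
D_t^2v-D_y^2v+Av=\mathcal Kv+\ba\cdot D^2v+\mathcal Zv+f,
\end{equation}
with $f$ bounded in $\cS^\infty$ and the other terms as follows.
\begin{itemize}
\item The term $\mathcal Kv=\kappa*\nabla v+\nabla\kappa*v$ comes from the second fundamental form of the fibres of $g_\zeta$, and from the Codazzi components of its curvature. It changes the number of base indices by one, and $|\mathcal Kv|\leq C\mu(|\nabla v|+|v|/\ell)$.
\item The tensor $\ba=g^{-1}-g_\zeta^{-1}$ satisfies $|\ba|+\lambda|D\ba|\leq C\mu^2\lambda^2$ and $|D_\alpha\ba|\leq C\mu^3\lambda^2$, by (\ref{sharp}).
\item The term $\mathcal Zv$ collects everything else, namely the terms containing $\kappa*\kappa$, $\partial\kappa$ or $h$, and the remaining nonlinear terms. By (\ref{sharp}) and (\ref{boot}), $|\mathcal Zv|\leq C\mu^2(|v|+\lambda|Dv|)$.
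\end{itemize}

The potential in $A$ has size $\lambda^{-2}$, so a crude energy estimate would lose $\exp(C\int dt/\lambda)$. To avoid this we separate the zero mode. On each fibre put $e=o/\pi$, $z=\langle v,e\rangle$, $u=v-ze$, and
\[
\bE=\|D_tv\|^2+\|D_yv\|^2+\|\nabla u\|^2+\|u/\ell\|^2+\mu^2\|v\|^2 .
\]

\begin{lem}\label{energy}
Assume (\ref{boot}). There are constants $c_0\in(0,1)$ and $\Lambda_0$ such that, for $\Lambda\geq\Lambda_0$ and $w_\Lambda=\exp\big(\Lambda(t+c_0|y|)^{-2}\big)$,
\[
\int w_\Lambda\bE\,dy\,\Big|_{t}\leq C\int w_\Lambda\bE\,dy\,\Big|_{0}+C\int_0^t\!\!\int w_\Lambda\|f\|^2\,dy\,dt' .
\]
\end{lem}

\begin{proof}
The explicit formula for $o$ gives $\|D_\alpha e\|\leq C\mu$, $\|D_\alpha D_\beta e\|\leq C\mu^2$, $\|\nabla e\|+\|e/\ell\|\leq C/\lambda$ and $\|\nabla D_te\|\leq C\mu/\lambda$. Hence $\mu|z|+|\partial z|\leq C\bE^{1/2}$, and
\begin{equation}\label{full}
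\|Dv\|+\|v/\ell\|\leq C\big(\bE^{1/2}+\|v\|/\lambda\big)\leq C(\mu\lambda)^{-1}\bE^{1/2}.
\end{equation}
We pair (\ref{linear}) with the multiplier
\[
M=D_tv-zD_te=(\partial_tz)\,e+D_tu,\qquad\|M\|\leq C\bE^{1/2}.
\]
Write $\equiv$ for equality modulo $O(\mu\bE)$. Recall that the fibre volume form does not depend on $(t,y)$.

Since $\|D_\alpha(zD_te)\|\leq C\mu\bE^{1/2}$, the base derivatives give
\[
\langle D_t^2v-D_y^2v,M\rangle\equiv\partial_t\Big(\tfrac12\|D_tv\|^2+\tfrac12\|D_yv\|^2-z\langle D_tv,D_te\rangle\Big)-\partial_y\langle D_yv,M\rangle .
\]
Since $Ae=0$, (\ref{comm}) and $|D_t\Rm(\gamma_\zeta)|\leq C\mu\ell^{-2}$ give
\[
\langle Av,M\rangle=\langle Au,D_tu\rangle\equiv\tfrac12\partial_t\langle Au,u\rangle .
\]

Next, $\|\mathcal Ku\|\leq C\mu\bE^{1/2}$. The tensor $\mathcal Ke$ has one base index, so it is orthogonal to $e$. Also $\|\ell\,\mathcal Ke\|\leq C\mu$ and $\|\ell D_t(z\mathcal Ke)\|\leq C\mu\bE^{1/2}$. Therefore
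\[
\langle\mathcal Kv,M\rangle\equiv z\langle\mathcal Ke,D_tu\rangle\equiv\partial_t\big(z\langle\mathcal Ke,u\rangle\big).
\]

By (\ref{full}), $\langle\mathcal Zv,M\rangle\equiv0$. In the term with $\ba$ we integrate by parts once. By (\ref{comm}),
\[
\|DM-D_tDv\|\leq C\lambda^{-1}\bE^{1/2}.
\]
So the remainders are bounded by a constant times
\[
\sup|D\ba|\,\|Dv\|\|M\|+\sup|\ba|\,\|Dv\|\,\lambda^{-1}\bE^{1/2}+\big(\sup|D_t\ba|+\mu\sup|\ba|\big)\|Dv\|^2,
\]
which is $O(\mu\bE)$ by (\ref{full}). Thus $\langle\ba\cdot D^2v,M\rangle\equiv\partial_tj^0+\partial_yj^1$, where
\[
|j^0|+|j^1|\leq C\sup|\ba|\,(\|Dv\|^2+\bE)\leq C\mu^2\lambda^2\bE+C\mu^2\|v\|^2 .
\]

Finally $\partial_t(\mu^2\|v\|^2)\equiv0$. Add a large multiple of this to the identities above. The cross terms under $\partial_t$ are $O(\mu\|v\|\bE^{1/2})$, so Lemma \ref{fibre}(2) yields
\[
\partial_tJ^0+\partial_yJ^1\leq C\mu J^0+\|f\|^2,\qquad C^{-1}\bE\leq J^0\leq C\bE,\qquad|J^1|\leq C_1J^0,
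\]
for some functions $J^0,J^1$ on $\mathcal B$ and a constant $C_1\geq1$. Take $c_0=1/(2C_1)$. Then $|\partial_yw_\Lambda|\leq c_0|\partial_tw_\Lambda|$ and $-\partial_tw_\Lambda\geq2\Lambda\mu w_\Lambda$. Multiply by $w_\Lambda$ and integrate. For large $\Lambda$, the derivatives of the weight absorb $C\mu J^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{deviation}]
By (\ref{flatness}), the right side in Lemma \ref{energy} is $O(\epsilon^p)$ for every $\Lambda$ and $p$. Also, any power of $\epsilon/\lambda$ is bounded by some $w_\Lambda$. Together with (\ref{full}), this proves the cases $j=0,1$ of
\begin{equation}\label{higher}
\sup_t\int\|\lambda^{-p}D^jv\|^2\,dy\leq C_{j,p}\qquad\text{for all }p .
\end{equation}

Suppose (\ref{higher}) holds up to order $j$. Apply $D^j$ to (\ref{reduced}), and use the ordinary energy estimate for the wave operator of $g$, with multiplier $w_\Lambda D_tD^jv$. By (\ref{comm}) and the bounds on $\ba$, every error term of order $j+1$ has coefficient $O(\mu)$. These terms are absorbed by the weight for large $\Lambda$. All other terms, including the curvature potential, involve at most $j$ derivatives of $v$, with coefficients $O(\lambda^{-C_j})$. In a nonlinear term, every factor but one has at most $j/2+1$ derivatives. So (\ref{higher}) follows at order $j+1$, provided $v$ is bounded pointwise up to order $j/2+1$.

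By (\ref{boot}) this gives (\ref{higher}) for $j\leq9$. The Sobolev inequality on balls of radius $c\lambda$ in the five dimensional slices costs three derivatives and a fixed power of $\lambda$. Hence $|D^jv|\leq C\lambda^{11}$ for $j\leq6$, which improves (\ref{boot}) when $\epsilon$ is small. So the solution exists up to $t=1$. The induction now continues for all $j$, with the pointwise bounds supplied by the Sobolev inequality.

The solutions are thus bounded in $\cS^\infty$. A subsequence converges as $d\to0$ to some $v\in\cS^\infty$, which solves the Cauchy problem on $\{r\leq9\}$.

By the Bianchi identity, $\Box_gW+\Ric(W)=0$. The Cauchy data of $W$ vanish, since $\hat q$ solves the constraints. Moreover $W\in\cS^\infty$ and $|\Ric(g)|\leq C\mu^2$. Apply the ordinary energy estimate to $|DW|^2+\mu^2|W|^2$, with weight $w_\Lambda$, on $\{r+2t\leq9\}$. The outer boundary is spacelike, and $t=y=0$ contributes nothing because $W\in\cS^\infty$. We conclude that $W=0$, so $\Ric(g)=0$.
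\end{proof}

The metric $g=\bar g+v$ extends smoothly across $\{t=y=0,\ r>0\}$, so it is smooth away from $\mathcal P$. The geometry of the ansatz passes to $g$:

\begin{cor}\label{bubbles}
(Transverse bubbles) On $\{r+2|t|\leq9\}$ we have $|g-g_\zeta|\leq C\mu^2\lambda^2$ and $|\Rm(g)-\Rm(\gamma_\zeta)|\leq C\mu/\lambda$. On $S_0$, the Kretschmann scalar of $g$ is comparable to $\zeta_0^{-2}$.
\end{cor}

\begin{proof}
Combine (\ref{sharp}), the Gauss--Codazzi equations for $g_\zeta$, and Theorem \ref{deviation}. On $S_0$, $|\Rm(\gamma_\zeta)|^2$ is a positive constant times $\zeta^{-2}$.
\end{proof}

\subsection{Behaviour at infinity}

Let $g_\infty=-dt^2+L^2dy^2+|dx|^2$. On $\{r\geq\frac14\}$, we modify the gauge background $\bar g$ where $r\geq12$ or $t\geq\frac34$, so that it equals $g_\infty$ where $r\geq13$ or $t\geq1$. On this region $\bar g-g_\infty$ is $O(\epsilon)$ in every $C^j$ norm, and it is compactly supported for $t\geq0$. The gauge data at $t=0$ are chosen as before, for this background.

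In this subsection $\partial$ denotes any Cartesian derivative, and $\psi=g-g_\infty$. For $(t_0,r_0)=(0,2)$ or $(\frac12,\frac14)$, put
\begin{gather*}
r_*(t)=r_0+t-t_0+\tfrac1{20}\big(1-(1+t-t_0)^{-1/2}\big),\\
\mathcal E(t)=\sum_{j=1}^8\int_{r\geq r_*(t)}(1+r-t)^{3/2}|\partial^j\psi|^2 .
\end{gather*}
The weight is of the kind used by Lindblad and Rodnianski \cite{LR}. In four spatial dimensions no null structure is needed.

\begin{lem}\label{exterior}
Take smooth invariant vacuum data in wave gauge on $\{t=t_0,\ r\geq r_0\}$, with $\psi\to0$ at infinity and $\mathcal E(t_0)\leq C\epsilon^2$. For small $\epsilon$ they have a smooth vacuum development on $\{t\geq t_0,\ r\geq r_*(t)\}$. It satisfies $\mathcal E(t)\leq C'\epsilon^2$ and $|\partial^j\psi|\leq C'\epsilon r^{-3/2}$ for $j\leq5$.
\end{lem}

\begin{proof}
By $U(2)$-invariance, $|\partial^j\psi|$ depends only on $(t,y,r)$. The Sobolev inequality on unit squares in the $(y,r)$-plane gives
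\begin{equation}\label{decay}
|\partial^j\psi|\leq Cr^{-3/2}(1+r-t)^{-3/4}\mathcal E^{1/2},\qquad1\leq j\leq6 .
\end{equation}
Integrating $\partial_r\psi$ from infinity, and using the Cauchy--Schwarz inequality in $r$ and the Sobolev inequality in $y$, gives $|\psi|\leq Cr^{-3/2}\mathcal E^{1/2}$. So while $\mathcal E=O(\epsilon^2)$, the speed of light is $1+O(\epsilon(1+t)^{-3/2})$, and the boundary $r=r_*(t)$ is spacelike.

The reduced equation is $g^{-1}\cdot\partial^2\psi=\partial\psi*\partial\psi$, up to compactly supported terms with coefficients $O(\epsilon)$. Commute with at most seven translations and apply the weighted energy identity. The boundary flux has the favourable sign. So does the term from differentiating the weight, apart from an error bounded by $C|\psi|$ times the weighted energy density. Hence
\[
\mathcal E'\leq C(1+t)^{-3/2}\big(\mathcal E^{3/2}+\epsilon\,\mathcal E^{1/2}\big).
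\]
This is integrable in time, which closes the estimate. The gauge condition propagates by uniqueness for the equation of $W$.
\end{proof}

By Lemma \ref{constraint}, the case $(t_0,r_0)=(0,2)$ applies to our data. For $0\leq t<\frac34$ the result agrees with Theorem \ref{deviation} on the overlap, by uniqueness. Reflecting in $t$ gives a smooth vacuum metric on $\{|t|<\frac34\}\setminus\mathcal P$. We then apply the case $(\frac12,\frac14)$ to this metric. This extends $g$ to all of $\mathcal M$.

Property (1) of Theorem \ref{main} follows from Theorem \ref{deviation}, Lemma \ref{exterior} and (\ref{decay}). The curve $\Gamma$ is a component of the fixed set of the isometry group generated by $y\mapsto-y$ and the stabiliser of $p$ in $U(2)$. So it is a geodesic. It is timelike and of finite length by Corollary \ref{bubbles}. Since $\zeta_0(t,0)=2\epsilon^2F(t)$, the same corollary gives property (2).

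Similarly, the surface where $y=0$ and $x$ lies on the positive real axis of $\C\times0$ is totally geodesic. So the null curves in it are null geodesics, and we call them \emph{radial}. On $\{r\geq\frac14\}$ they satisfy $|dr/dt|=1+O(\epsilon r^{-3/2})$. The Christoffel symbols are $O(\epsilon r^{-3/2})$, so a suitable affine parameter $s$ satisfies $dt/ds=1+O(\epsilon)$.

\begin{cor}\label{visible}
(Visibility) The geodesic $\Gamma$ lies in the past of the point $t=\frac12$, $r=\frac9{20}$ of this surface. The outgoing radial null geodesic from that point is future complete, and $r-t=-\frac1{20}+O(\epsilon)$ along it.
\end{cor}

\begin{proof}
We have $|\partial_r|_{\gamma_\zeta}\leq1$, and $g$ is uniformly close to $g_\zeta$. So curves in $\{y=0\}$ that move radially with $|dr/dt|\leq\frac{19}{20}$ are timelike. Given $t_1<0$, follow $\Gamma$ from $\Gamma(t_1)$ until the diameter $O(\lambda)$ of $S_0$ is much smaller than $|t|$. Cross $S_0$ to the foot of the real axis before time $0$, and then move outwards. This reaches the stated point and avoids $\mathcal P$. The rest follows by integrating $dr/dt$; the geodesic stays in $\{r>t-\frac15\}$.
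\end{proof}

This is property (3). The same curves show that, for each $t_1<0$, the future $I^+(\Gamma(t_1))$ contains a punctured neighbourhood of $\mathcal P$. We finish with the incompleteness of null infinity, measured as in \cite{C99} by ingoing null geodesics.

\begin{cor}\label{scri}
(Incomplete null infinity) Let $\mathcal D$ be the maximal globally hyperbolic development \cite{CG} of $\Sigma$. Fix an outgoing radial null geodesic starting on $\Sigma\cap\{r\geq1\}$. From each of its points with $t\geq1$, launch the ingoing radial null geodesic $\nu$, normalised by $dt/ds=1$. Then the future affine lengths of these geodesics in $\mathcal D$ are uniformly bounded.
\end{cor}

\begin{proof}
Let $\mathcal D_0\subset\mathcal M$ be the interior of the domain of dependence of $\Sigma$. It embeds in $\mathcal D$, and it contains $\Gamma$ and the initial point of $\nu$. In $\mathcal M$, the geodesic $\nu$ reaches $r-t=-\frac1{10}$ within a uniformly bounded affine length. By Corollary \ref{visible}, the past of that point contains the inextendible curve $\Gamma$, so the point is not in $\mathcal D_0$. Let $p_*$ be the first point of $\nu$ outside $\mathcal D_0$.

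The future boundary of $\mathcal M$ is spacelike. So a past inextendible causal curve which starts above $\Sigma$ and misses it must tend to $\mathcal P$. Such curves start arbitrarily near $p_*$, and by the limit curve theorem one starts at $p_*$. It enters every $I^+(\Gamma(t_1))$. Hence $\Gamma$ lies in the union of the pasts of the points of $\nu$ before $p_*$. Above $\Sigma$, these pasts lie in $\mathcal D_0$.

Suppose $\nu$ continued in $\mathcal D$ up to the parameter of $p_*$, reaching a point $p'$. Then $\Gamma$ would lie in the compact set $J^-(p')\cap J^+(\Sigma)\subset\mathcal D$. This contradicts the blow-up of the Kretschmann scalar along $\Gamma$.
\end{proof}

This is property (4), and the proof of Theorem \ref{main} is complete.

\end{document}
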